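\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\ho}{\mathfrak{h}^\circ}
\newcommand{\hreg}{\mathfrak{h}^\circ_{\mathrm{reg}}}
\newcommand{\hk}{\mathfrak{h}^\circ_{\mathfrak{k}}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\D}{\mathcal{D}}
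\newcommand{\PP}{\mathcal{P}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}

\begin{document}

\title[On Duflo's conjecture]{On Duflo's conjecture for Riemannian homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every Lie group $G$ and every compact subgroup $H$, the center of the algebra of invariant differential operators on $G/H$ is isomorphic to the center of the Poisson algebra of their symbols. This settles Duflo's conjecture for Riemannian homogeneous spaces, with no assumption on $G$ and no localization. To construct the isomorphism we extend Casimir functions from $\ho$ to $\g^*$ along a stabilizer bundle and quantize the extensions. We then show that the result has no poles along the singular orbit type strata.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the quantization of the Casimir functions of the reduced space $T^*(G/H)/G=\ho/H$, where $H$ is a compact subgroup of a Lie group $G$. The $G$-invariant differential operators on $G/H$ form a filtered algebra $\D$. Their symbols form the Poisson algebra $\PP$ of $H$-invariant polynomials on the annihilator $\ho\subset\g^*$. A conjecture of Duflo from 1986 \cite{Du86} asserts, in this setting, that the two centers are isomorphic algebras:
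\begin{equation}\label{conj}
Z(\D)\simeq Z(\PP).
\end{equation}
We prove \eqref{conj} for all such pairs $(G,H)$.

For trivial $H$ this is Duflo's theorem \cite{Du77}. For Riemannian symmetric spaces it follows from the theorems of Harish-Chandra and Chevalley (see \cite{He}), and for reductive $G$ from the work of Knop \cite{Kn90,Kn94}. For nonreductive $G$ the strongest results we know are those of Rybnikov \cite{Ry04}. He proved \eqref{conj} when $G$ is the semidirect product of $H$ with a Heisenberg group. For a wider class, which contains the commutative spaces of \cite{Vi}, he proved that certain localizations of the two centers are isomorphic.

After collecting some preliminary results in Section 2, we show in Section 3 how to extend an element $f\in Z(\PP)$ to a Casimir function $\tilde f$ of $\g^*$. Here we use the main idea of Perlmutter and Rodr\'iguez-Olmos \cite{PeRo}, who also describe the Poisson strata of $\ho/H$. Where a proper action has a single orbit type, the stabilizer algebras form a vector bundle, and constructions for free actions can be carried out on a fixed point set and then spread by the group. We apply this to the regular part of $\ho$. It need not be transverse to the coadjoint orbits, but it becomes transverse when thickened by its stabilizer bundle, and this determines $\tilde f$.

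In Section 4 we quantize $\tilde f$ with Kontsevich's local form of the Duflo map. The resulting map is multiplicative and takes central values, but its coefficients are a priori only rational functions on $\ho$. Their poles can lie only along the strata of codimension one in $\ho/H$.

In Section 5 we rule out these poles. The strata in question are of three types. For two of them the problem reduces to a computation with a quadratic Casimir function. For the third we blow up a Poisson submanifold of $\g^*$, after which the stabilizers again form a bundle.

Finally, in Section 6 we obtain \eqref{conj} as Theorem \ref{main}. In particular $\D\simeq\PP$ for every commutative space.

We remark that Duflo's question also allows noncompact isotropy groups and twists by a character of $\h$. We do not treat these. Kontsevich's formulas were applied to the question for symmetric pairs, in a different way, by Cattaneo and Torossian \cite{CaTo}.

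\section{Background and preliminaries}

\subsection{Invariant operators and their symbols}
We have
\[
\D=\bigl(U(\g)/U(\g)\h\bigr)^H,\qquad \PP=\R[\ho]^H .
\]
Since $H$ is compact, $\operatorname{gr}\D=\PP$. The commutator induces on $\PP$ the reduction of the Lie-Poisson bracket, for which our convention is $\{x,y\}=[x,y]$ on $\g$.

Neither algebra changes if we replace $G$ by $G^0H$ and divide by the kernel of the action on the homogeneous space. We therefore assume that $\h$ contains no nonzero ideal of $\g$. The Killing form $B$ of $\g$ is then negative definite on $\h$.

We write $x^\flat=B(x,\cdot)\in\g^*$ and denote coadjoint actions by a dot. The kernel of $\Omega_\xi(a,b)=\langle\xi,[a,b]\rangle$ is the stabilizer $\g_\xi$. For a subalgebra $\fk\subset\h$, we write $\rho_\fk$ for half the sum of its positive roots and $|\cdot|$ for the norm on weights induced by $B$. Smooth functions may take complex values.

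A \emph{Casimir} is a smooth function on an open subset of a Poisson manifold whose Hamiltonian vector field is zero. The Hamiltonian vector fields of the elements of $\h$ and of $S(\g)^H$ are tangent to $\ho$. A \emph{reduced Casimir} is a smooth function on an open subset of $\ho$ that is annihilated by all of them. Every element of $Z(\PP)$ is a reduced Casimir.

\subsection{Orbit types in $\ho$}
For $\xi\in\ho$ put $\fk=\h_\xi$, and let $\hk$ be the space of $\fk$-fixed vectors in $\ho$. The slice representation $\ho/\h\cdot\xi$ fits into an exact sequence
\begin{equation}\label{slice}
0\to W_\xi\to\ho/\h\cdot\xi\to(\g_\xi/\fk)^*\to0,\qquad W_\xi=(\ho\cap\g\cdot\xi)/\h\cdot\xi .
\end{equation}
Here $W_\xi$ is the symplectic normal space of the isotropic subspace $\h\cdot\xi\subset\g\cdot\xi$.

We call $\xi$ \emph{regular} if $\fk$ acts trivially on the slice. The regular points form an open dense set $\hreg$, over which the stabilizer algebras are conjugate and form a vector bundle. We denote by $|\rho_0|$ the common value of $|\rho_{\h_\xi}|$ on $\hreg$.

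We call $\xi$ a \emph{boundary point} if the slice representation of $H_\xi$ is the sum of a trivial representation and a representation $V$, with $\dim V\geq2$, that is transitive on the unit sphere. Then $V$ is a nontrivial irreducible $\fk$-module. By the slice theorem, the $H$-translates of a small neighborhood of $\xi$ in $\hk$ fill a neighborhood of $\xi$ in $\ho$ if $\xi$ is regular. If $\xi$ is a boundary point they fill a neighborhood of $\xi$ in its stratum, which has codimension $\dim V$, and all other nearby points are regular.

Let $\Lambda\subset\ho_\C$ be the Zariski open set where the stabilizer in $\h_\C$ has minimal dimension and is nondegenerate for $B$. Its set of real points is $\hreg$.

\begin{lemma}\label{poles}
Let $\varphi$ be an $H$-invariant rational function on $\ho$ that has no poles on $\Lambda$ and is not a polynomial. Then $|\varphi|$ tends to infinity at every point of a nonempty open subset of some stratum of boundary points.
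\end{lemma}

\begin{proof}
The categorical quotient $Q=\ho_\C/\!/H_\C$ is a normal variety. The closures of its Luna strata \cite{Lu} are the Zariski closures of the orbit type strata of $\ho/H$ \cite[Proposition 5.8]{Sc}. The principal slice representation is trivial. Hence, by Luna's slice theorem, the fibers over the principal stratum $Q_0$ are single orbits, with stabilizers conjugate to the complexified principal stabilizer. These fibers lie in $\Lambda$, so $\varphi$ descends to a regular function on $Q_0$.

By normality $\varphi$ has a pole along a divisor, which must be the closure of a stratum. Thus $1/\varphi$ is defined and vanishes on a nonempty open subset of a stratum of codimension one in $\ho/H$. The nontrivial part $V$ of the slice representation there has a one-dimensional orbit space. If $\dim V=1$, the stratum would lie in $\hreg\subset\Lambda$. So it consists of boundary points.
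\end{proof}

\subsection{Kontsevich's formulas}
Let $\U$ be Kontsevich's formality morphism on $\R^d$ \cite{Ko}. A Poisson structure $\pi$ on an open subset of $\R^d$ determines a star product $u\star v=uv+\frac\hbar2\{u,v\}+\cdots$ and a twisted $L_\infty$-morphism with components $\U^\pi_1,\U^\pi_2,\dots$. On functions, $\U^\pi_1$ is a series of differential operators $\tau=1+O(\hbar^2)$.

Both $\star$ and $\tau$ are sums over graphs. Each internal vertex carries a copy of $\pi$ and emits two edges, which differentiate their targets. The weight of a graph is the integral of a product of one-forms, one for each edge. Each form depends only on the positions of the endpoints of its edge in the upper half plane, modulo the two-dimensional affine group. We use the following results from \cite[\S\S7.3, 8.2, 8.3]{Ko}. A detailed proof of (i) is in \cite{MaTo}.

\begin{theorem}[Kontsevich]\label{kont}\
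\begin{itemize}
\item[(i)] If $F$ and $F'$ are Casimirs, then $\tau F$ is central and $\tau(FF')=\tau F\star\tau F'$.
\item[(ii)] The morphism $\U$ commutes with affine changes of coordinates, and its components of order at least two vanish when one argument is a linear vector field. In particular $[\tau F,u]_\star=\hbar\{F,u\}$ if the Hamiltonian vector field of $F$ is linear.
\item[(iii)] On $\g^*$, the operations $\star$ and $\tau$ are homogeneous for $\deg\hbar=1$, and $\tau x=x$ for $x\in\g$. At $\hbar=1$ the identity of $\g$ extends to an isomorphism $U(\g)\simeq(S(\g),\star)$, under which $\tau$ is the Duflo map on $S(\g)^\g$.
\end{itemize}
\end{theorem}

For example, on the dual of a subalgebra $\fk\subset\h$ with basis $x_a$,
\begin{equation}\label{duflo}
\tau\Bigl(\sum B^{ab}x_ax_b\Bigr)=\sum B^{ab}x_a\star x_b+\hbar^2|\rho_\fk|^2,
\end{equation}
where $(B^{ab})$ is the inverse of the matrix of $B|_\fk$. From now on $\star$ and $\tau$ refer to linear coordinates on $\g^*$. We will need to compute in other charts as well.

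\begin{lemma}\label{change}
Let $K\subset H_\xi$ be a compact subgroup. Take a $K$-equivariant chart of $\g^*$ centered at $\xi$, with values in a representation of $K$, and let $\star'$ and $\tau'$ be computed in this chart. Near $\xi$ there is a $K$-equivariant series of differential operators $T=1+O(\hbar)$ such that
\[
T(u\star v)=Tu\star'Tv,\qquad T\tau F=\tau'F .
\]
Here $F$ is any Casimir on an open subset of the domain of $T$, or any element of the Lie algebra of $K$.
\end{lemma}

\begin{proof}
Put the origin at $\xi$. By affine invariance we may assume that the change of coordinates $\phi$ is tangent to the identity. Then $\phi_t(u)=t^{-1}\phi(tu)$ is an equivariant isotopy from the identity to $\phi$. Define the invariant vector field $X_t$ by $\frac d{dt}\phi_t^*=X_t\phi_t^*$. Put $\pi_t=\phi_t^*\pi$, $F_t=\phi_t^*F$ and $D_t=\U_1^{\pi_t}(X_t)=X_t+O(\hbar)$. The first two relations of an $L_\infty$-morphism give
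\[
\frac d{dt}\star_t=[D_t,\star_t],\qquad
\frac d{dt}\tau_tF_t=D_t\tau_tF_t\pm\hbar\,\U_2^{\pi_t}(X_t,[\pi_t,F_t]).
\]
The coboundary of $\U_2^{\pi_t}(X_t,F_t)$ does not appear, because this element is zero for degree reasons. For our functions $F$ the vector field $[\pi_t,F_t]$ is zero or linear, so the last term vanishes by Theorem \ref{kont}(ii).

Let $S_t$ solve $\dot S_t=D_tS_t$ with $S_0=1$. Then $(\phi_t^*)^{-1}S_t$ is given by iterated integrals of differential operators that are $O(\hbar)$. Its value at $t=1$ is the required $T$.
\end{proof}

\subsection{Reduction by the left ideal}
For $U\subset\ho$ open, let $\A(U)$ be the algebra, under $\star$, of power series in $\hbar$ whose coefficients are infinite jets along $U$ of smooth functions on $\g^*$. Let $\I=\A(U)\star\h$, and write $\equiv$ for congruence modulo this left ideal. Fix a basis $h_i$ of $\h$ and an $H$-invariant complement $\fm$. Then $\ho\simeq\fm^*$ and $\A(U)=C^\infty(U)[[h,\hbar]]$. We claim that
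\begin{equation}\label{pbw}
\A(U)=C^\infty(U)[[\hbar]]\oplus\I .
\end{equation}

Indeed, Taylor's formula gives $u=u|_U+\sum u_ih_i=u|_U+\sum u_i\star h_i+\hbar u'$, and iterating shows that the two summands span. Next suppose that $\sum u_i\star h_i$ is divisible by $\hbar$. Then $u_i=\sum b_{ij}h_j$ modulo $\hbar$ with $b_{ij}$ antisymmetric, and
\[
\sum b_{ij}\star h_j\star h_i=\tfrac\hbar2\sum b_{ij}\star[h_j,h_i].
\]
Thus $\I\cap\hbar\A(U)=\hbar\I$, which implies that the sum is direct.

Let $R$ be the projection onto the first summand of \eqref{pbw}. It is $H$-equivariant and homogeneous. By the iteration above, each coefficient of $Ru$ is a finite combination, with polynomial coefficients, of derivatives of $u$ evaluated on $U$. At $\hbar=1$ we obtain an identification of $\D$ with $S(\fm)^H$, with product $R(u\star v)$.

\section{Extension of Casimir functions}

\subsection{Cross-sections}
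We use repeatedly the following principle. Let $\mathfrak l$ be a Lie algebra and let $E\subset\mathfrak l^*$ be a subspace that is transverse at $\xi\in E$ to the coadjoint orbit. Let $\varphi$ be a function on $E$ near $\xi$ such that $d\varphi(\zeta)$ vanishes on $E\cap\mathfrak l\cdot\zeta$ for every $\zeta$. Then $\varphi$ extends uniquely to a Casimir near $\xi$. This holds because $(g,\zeta)\mapsto g\cdot\zeta$ is a submersion near $(1,\xi)$, and $\varphi(\zeta)$ is locally constant on its fibers.

Call a subalgebra $\fp\subset\g$ \emph{split} if $B|_\fp$ is nondegenerate and $\g$ is a semisimple $\fp$-module. Every subalgebra of $\h$ is split. For split $\fp$ we have
\[
\g=\fp\oplus\fc_\fp\oplus\fq_\fp,\qquad \fc_\fp=\g^\fp\cap\fp^\perp,\qquad\fq_\fp=[\fp,\fp^\perp],
\]
where $\perp$ refers to $B$. The space $\fc_\fp$ is a subalgebra, and $\fq_\fp$ is stable under $\fp\oplus\fc_\fp$. We regard the duals of the summands as subspaces of $\g^*$, so that $\fp^*=\fp^\flat$.

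We first work on the fixed point set, where $\h\cap\fc_\fk$ acts locally freely.

\begin{lemma}\label{fixed}
Let $\xi$ be a regular or a boundary point, and $\fk=\h_\xi$. Then $\hk$ is transverse at $\xi$ to the coadjoint orbit of $\fc_\fk$ in $\fc_\fk^*$. If $f$ is a reduced Casimir near $\xi$, its restriction to $\hk$ extends to a Casimir of $\fc_\fk^*$ near $\xi$.
\end{lemma}

\begin{proof}
The space $\hk$ is the annihilator in $\fc_\fk^*$ of $\h\cap\fc_\fk$. This algebra meets $\g_\xi$ in $\fk\cap\fc_\fk=0$, which proves transversality.

Let $a\in\g$ and $\eta\in\ho$ satisfy $a\cdot\eta\in\ho$. This means that $a$ annihilates $\h\cdot\eta$, so $a$ defines a linear form on the slice at $\eta$. Suppose this form is fixed by $H_\eta$. Averaging over $H_\eta$ then changes $a$ by an element of $\h$. By the slice theorem and polynomial approximation, the average is $dP(\eta)$ for some $P\in S(\g)^H$. Hence $df(\eta)(a\cdot\eta)=0$.

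This applies to every such $a$ when $\eta$ is principal. The conclusion persists for regular $\eta$ by continuity, since $\h\cdot\eta$ has constant dimension on $\hreg$. It also applies when $\eta\in\hk$ is near a boundary point $\xi$ and $a\in\fc_\fk$, since $V^\fk=0$. The extension principle finishes the proof.
\end{proof}

To pass from $\fc_\fk^*$ to $\g^*$ we use a version of the cross-section construction of Guillemin and Sternberg \cite{GuSt}.

\begin{proposition}\label{cross}
Let $\xi$, $\fk$ and $f$ be as in Lemma \ref{fixed}. Let $\fp$ be a split subalgebra that is an ideal of $\g_\xi$, with $\fp^\fk\subset\fk\subset\fp\subset\ker\xi$. Then there are Casimirs $F$ and $c_\fp$ on a neighborhood of $\xi$ in $\g^*$ with the following properties.
\begin{itemize}
\item[(i)] $c_\fp(\gamma+x^\flat)=B(x,x)$ for $\gamma\in\fc_\fp^*$ and $x\in\fp$. The quadratic part of $c_\fp$ at $\xi$ is the form dual to $B|_\fp$, composed with restriction to $\fp$.
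\item[(ii)] For $\eta\in\ho$ and small $y\in\h_\eta$,
\[
F(\eta+y^\flat)=F(\eta),\qquad c_\fp(\eta+y^\flat)=c_\fp(\eta)+B(y,y).
\]
\item[(iii)] On $\hk$ we have $F=f$ and $c_\fp=0$.
\end{itemize}
\end{proposition}

\begin{proof}
The hypotheses give $\xi\in\fc_\fp^*$ and $\g_\xi\subset\fp\oplus\fc_\fp$. So $\Omega_\xi$ is nondegenerate on $\fq_\fp$, and
\[
\fq_\fp\times\fc_\fp^*\times\fp\to\g^*,\qquad(a,\gamma,x)\mapsto\exp(a)\cdot(\gamma+x^\flat)
\]
is a $\fk$-equivariant local diffeomorphism at $(0,\xi,0)$. Near $\xi$, the coadjoint orbits meet $\fc_\fp^*\oplus\fp^*$ in orbits of $\fc_\fp\oplus\fp$. By the extension principle, every $(\fc_\fp\oplus\fp)$-invariant function of $(\gamma,x)$ is a Casimir. Let $\varphi$ be the Casimir of $\fc_\fk^*\supset\fc_\fp^*$ given by Lemma \ref{fixed}. We set $F=\varphi(\gamma)$ and $c_\fp=B(x,x)$. Then (i) is clear.

For (ii) we may translate $\eta$ by $H$ and assume $\h_\eta\subset\fk$. By equivariance, $y$ commutes with the coordinate $a$ of $\eta$. Hence $\eta+y^\flat$ has coordinates $(a,\gamma,x+y)$, and $B(x,y)=\langle\eta,y\rangle=0$. This proves (ii).

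If $\eta\in\hk$, then $x\in\fp^\fk\subset\fk$ and $B(x,\fk)=0$, so $x=0$. Finally, $F|_{\fc_\fk^*}$ and $\varphi$ are Casimirs of $\fc_\fk^*$ that agree on $\fc_\fp^*$. This subspace is transverse at $\xi$ to the orbit of $\fc_\fk=\fc_\fp\oplus\fq_\fp^\fk$, so they are equal. This proves (iii).
\end{proof}

\subsection{Extension along the stabilizer bundle}
At a regular point, \eqref{slice} shows that $\fk$ is an ideal of $\g_\xi$, so we can take $\fp=\fk$.

\begin{proposition}\label{extension}
Let $f$ be a reduced Casimir on an open set $U\subset\hreg$. There are unique germs along $U$ of Casimirs $\tilde f$ and $c$ of $\g^*$ such that
\begin{equation}\label{flat}
\tilde f(\eta+y^\flat)=f(\eta),\qquad c(\eta+y^\flat)=B(y,y)
\end{equation}
for $\eta\in U$ and small $y\in\h_\eta$. The map $f\mapsto\tilde f$ is an algebra homomorphism that commutes with $H$ and with dilations.

Moreover, let $\xi_1\in\Lambda$. Each derivative of $\tilde f$, evaluated on $U$, has the form $Ef$. Here $E$ is a differential operator on $\ho$, independent of $f$, whose coefficients are rational functions with no pole at $\xi_1$.
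\end{proposition}

\begin{proof}
Local existence is Proposition \ref{cross}. The space $\ho+\g\cdot\eta$ is the annihilator of $\h_\eta$, and $\h_\eta^\flat$ is a complement to it. Thus the points $\eta+y^\flat$ form a manifold transverse to the coadjoint orbits. This gives uniqueness, and with it the properties of $f\mapsto\tilde f$.

For the last statement, choose a subspace $\fa\subset\g_\C$ that maps isomorphically onto $(\ho_\C+\g_\C\cdot\xi_1)/\ho_\C$. Choose also a rational frame $y_i(\eta)$ of the stabilizer bundle near $\xi_1$. On a Zariski neighborhood of $\xi_1$, the vectors $\nu=a\cdot\eta+\sum t_iy_i(\eta)^\flat$, with $a\in\fa$, parametrize a complement to $\ho_\C$. At real points $\eta$ we have the identity of power series in $(a,t)$
\[
\tilde f\Bigl(\exp(a)\cdot\bigl(\eta+\textstyle\sum t_iy_i(\eta)^\flat\bigr)\Bigr)=f(\eta).
\]
Its part of degree $k$ expresses $d^k\tilde f(\eta)(\nu,\dots,\nu)$ through derivatives of lower order. The other derivatives of order $k$ are obtained by differentiating those of lower order along $\ho$. Induction on $k$ completes the proof.
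\end{proof}

By uniqueness, the Casimirs of Proposition \ref{cross} satisfy, along the regular set,
\begin{equation}\label{compare}
F=\widetilde{F|_{\ho}},\qquad c_\fp=\widetilde{c_\fp|_{\ho}}+c .
\end{equation}

\section{Quantization over the regular set}

\subsection{The central homomorphism}
\begin{definition}
For a reduced Casimir $f$ we set, over the regular points of its domain,
\[
z(f)=R(\tau\tilde f)=\sum_{j\geq0}\hbar^jz_j(f).
\]
\end{definition}

\begin{proposition}\label{generic}
Let $f,f'\in Z(\PP)$, with $f$ homogeneous of degree $d$. Then $z_0(f)=f$, and $z_j(f)$ is an $H$-invariant rational function, homogeneous of degree $d-j$, with no poles on $\Lambda$. Furthermore, for $u\in S(\fm)^H$,
\[
R(u\star z(f))=R(z(f)\star u),\qquad z(ff')=R(z(f')\star z(f)).
\]
\end{proposition}

\begin{proof}
The first statement follows from Proposition \ref{extension} and the properties of $\tau$ and $R$. By Theorem \ref{kont}, $u$ commutes with $\h$, so $\I\star u\subset\I$. Since $\tau\tilde f$ is central,
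\[
u\star z(f)\equiv u\star\tau\tilde f=\tau\tilde f\star u\equiv z(f)\star u .
\]
In the same way, $z(ff')\equiv\tau\tilde f\star\tau\tilde f'\equiv\tau\tilde f\star z(f')=z(f')\star\tau\tilde f\equiv z(f')\star z(f)$.
\end{proof}

\subsection{The quadratic Casimir}
To control the poles we need the exact value of $\tau c_\fk$ modulo $\I$. In this subsection $\xi$ is a regular or a boundary point at which $\fk=\h_\xi$ is an ideal of $\g_\xi$, and $K$ is the identity component of $H_\xi$.

We use the equivariant splitting theorem \cite{FrMa}. It states that near a fixed point of a compact group of Poisson automorphisms, a Poisson manifold is equivariantly the product of a symplectic representation and a Poisson manifold whose bivector vanishes at the point.

\begin{lemma}\label{chart}
Let $\fa$ be a $K$-invariant complement to $\fk$ in $\h$. There is a $K$-equivariant chart $(p,q,w,\mu,y)$ centered at $\xi$, with values in $\fa^*\times\fa\times W_\xi\times\fk^*\times\R^l$, such that:
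\begin{itemize}
\item[(i)] The brackets of $(p,q,w)$ are the constant symplectic ones, and those of $\mu$ are the Lie-Poisson ones. The three groups $(p,q,w)$, $\mu$ and $y$ commute with each other.
\item[(ii)] On $\ho$ we have $p=0$, and $(q,w,y)$ are coordinates.
\item[(iii)] For $x\in\fk$ we have $x=x_{pq}+x_W+\mu_x$, where $x_{pq}$ and $x_W$ are the quadratic Hamiltonians of $x$ on $\fa^*\times\fa$ and $W_\xi$. Moreover, $c_\fk=\sum B^{ab}\mu_{x_a}\mu_{x_b}$.
\end{itemize}
\end{lemma}

\begin{proof}
The isotropic subspace $\h\cdot\xi\subset\g\cdot\xi$ has an invariant coisotropic complement. By the splitting theorem there is therefore an invariant coisotropic submanifold $C$ through $\xi$ complementary to $\h\cdot\xi$. Define $q(\zeta)\in\fa$ by $\zeta\in\exp(q)\cdot C$. The level sets of $q$ are coisotropic, so its components commute.

Put $\theta_i(q)=(\partial_i\exp q)\exp(-q)\in\h$ and $p_i(\zeta)=\langle\zeta,\theta_i(q)\rangle$. These functions vanish on $\ho$, and $\{q_i,p_j\}=\delta_{ij}$. The Maurer-Cartan equation gives
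\[
\{p_i,p_j\}=\langle\zeta,[\theta_i,\theta_j]-\partial_i\theta_j+\partial_j\theta_i\rangle=0 .
\]
The commuting Hamiltonian flows of $p$ and $q$ split off the factor $\fa^*\times\fa$ equivariantly. The splitting theorem writes the other factor as $W_\xi\times Y$, with $T^*_\xi Y=\g_\xi$.

The functions $\mu_x=x-x_{pq}-x_W$ form an equivariant momentum map on $Y$, and $d\mu_x(\xi)=x$. Since $K$ acts trivially on $\g_\xi/\fk$, we can complete them to a chart of $Y$ by invariant functions $y$, which then commute with $\mu$. This proves (i). The differentials of $p$ and $\mu$ at $\xi$ span $\h$, which proves (ii).

For $\gamma\in\fc_\fk^*$ and $x\in\fk$, the point $\gamma+x^\flat$ is fixed by a maximal torus of $K$. A quadratic momentum map vanishes at any such point, so $\mu=x^\flat|_\fk$ there. The Casimirs $c_\fk$ and $\sum B^{ab}\mu_{x_a}\mu_{x_b}$ thus agree on a transversal to the orbits, and they are equal.
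\end{proof}

In the Moyal algebra of $W_\xi$ consider the element
\[
\Delta=\sum B^{ab}(x_a)_W\star(x_b)_W+\hbar^2|\rho_\fk|^2 .
\]

\begin{proposition}\label{value}
There are a neighborhood $U$ of $\xi$ in $\ho$, a homomorphism $u\mapsto\hat u=u+O(\hbar)$ from the Moyal algebra of $W_\xi$ to $\A(U)$, and an invertible $n\in\A(U)$ such that
\begin{equation}\label{delta}
\tau c_\fk\star n\equiv\hat\Delta\star n .
\end{equation}
In particular, over $\hreg$,
\begin{equation}\label{constant}
\tau c\equiv\hbar^2|\rho_0|^2 .
\end{equation}
\end{proposition}

\begin{proof}
We compute $\star'$ and $\tau'$ in the chart of Lemma \ref{chart}. The bivector is a sum of three blocks, one for each group of coordinates. Suppose the arguments depend only on $(p,q,w)$, or only on $\mu$. In a nonzero term of the graph expansion, the vertices carrying the other two blocks send all their edges to each other. If there are $s\geq1$ such vertices, their $2s$ one-forms are pulled back from a space of dimension $2s-2$, so the weight is zero.

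It follows that on functions of $(p,q,w)$ the product $\star'$ is the Moyal product and $\tau'$ is the identity. On functions of $\mu$, both are the operations of $\fk^*$. The Hamiltonian vector field of $\mu_x$ is linear, so these two subalgebras commute by Theorem \ref{kont}(ii). Put $\hat u=T^{-1}u$, with $T$ from Lemma \ref{change}. That lemma and \eqref{duflo} give
\begin{equation}\label{hat}
x=\hat x_{pq}+\hat x_W+\hat\mu_x,\qquad
\tau c_\fk=\sum B^{ab}\hat\mu_{x_a}\star\hat\mu_{x_b}+\hbar^2|\rho_\fk|^2 .
\end{equation}

Since $p$ vanishes on $\ho$, the operators $\nabla_i=\hbar^{-1}\hat p_i\star{}$ act on $\A(U)/\I=C^\infty(U)[[\hbar]]$. They commute, and modulo $\hbar$ each is $-\partial/\partial q_i$ plus a function. They thus define, modulo $\hbar$, a flat connection in the $q$-directions. By the Poincar\'e lemma we can solve the equations $\nabla_in=0$ order by order, with $n=n_0+O(\hbar)$ and $n_0(\xi)=1$. After averaging we may assume that $n$ is $K$-invariant. It is invertible near $\xi$.

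For $x\in\fk$ we now have $x\star n=n\star x\equiv0$. The Hamiltonian $x_{pq}$ is a combination of the products $q_i\star'p_j$ with no constant term, because $x$ has trace zero on $\fa$. So $\hat x_{pq}\star n\equiv0$, and therefore $\hat\mu_x\star n\equiv-\hat x_W\star n$. Since the elements $\hat\mu_x$ commute with the Moyal algebra, \eqref{hat} gives \eqref{delta}.

If $\xi$ is regular, then $c_\fk=c$ and $\fk$ acts trivially on $W_\xi$, so $\Delta=\hbar^2|\rho_0|^2$. Multiplying \eqref{delta} on the left by $n^{-1}$ and using that $\tau c$ is central, we get \eqref{constant}.
\end{proof}

\section{The boundary strata}

\subsection{Three types of boundary points}
Let $\xi$ be a boundary point, and write $\fk=\h_\xi$, $\fc=\fc_\fk$ and $\fq=\fq_\fk$. For $\zeta\in\fc^*\oplus\fk^\flat$, the spaces $\fk\oplus\fc$ and $\fq$ are orthogonal for $\Omega_\zeta$. Hence $\g_\zeta$ is the sum of its intersections with them. We put
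\[
V_\zeta=\g_\zeta\cap\fq=\ker(\Omega_\zeta|_\fq).
\]
For $\eta\in\fc^*$ we have $\g_\eta=\fk\oplus\fc_\eta\oplus V_\eta$, and this sum is orthogonal for $B$.

We call $\xi$ \emph{generic} if the dimension of $V_\eta$ and the rank of $B$ on it are constant for $\eta\in\hk$ near $\xi$. By semicontinuity, generic points are dense in the stratum. By the transversality in Lemma \ref{fixed}, the two numbers are then constant near $\xi$ in all of $\fc^*$.

Let $\xi$ be generic and let $\eta\in\fc^*$ be near $\xi$. The derivative of a family of forms of constant rank vanishes on the kernel. Thus all of $\fc^*$ annihilates $[V_\eta,V_\eta]$. It follows that $\fk\oplus V_\eta$ is an ideal of $\g_\eta$.

By \eqref{slice}, the $\fk$-module $V_\xi$ is zero or isomorphic to $V$. Since $V$ is irreducible, $\xi$ is of one of three types.
\begin{itemize}
\item \emph{Symplectic type}: $V_\xi=0$. Then $W_\xi$ is the sum of $V$ and a trivial module.
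\item \emph{Reductive type}: $V_\xi\simeq V$ and $B$ is nondegenerate on $V_\xi$.
\item \emph{Nilpotent type}: $V_\xi\simeq V$ and $B$ is zero on $V_\xi$.
\end{itemize}
Examples are given, in this order, by a Heisenberg group with the action of $U(n)$, a round sphere and a Euclidean space.

\subsection{Symplectic and reductive type}
For these two types $\fp=\fk\oplus V_\xi$ satisfies the hypotheses of Proposition \ref{cross}. Indeed, $\fp$ has a nondegenerate trace form, so it is reductive. Its center lies in $\fp^\fk\subset\fk$, so $\g$ is a semisimple $\fp$-module.

By the slice theorem and Whitney's theorem on even functions, an $\h$-invariant smooth function on $\ho$ near $\xi$ is a smooth function of $|v|^2$, $v\in V$, and of the trivial part of the slice. We call such a function $\lambda$ a \emph{defining function} if it vanishes on the stratum of $\xi$ and has nonzero Hessian at $\xi$. It is then $|v|^2$ times a nonvanishing function. So it divides every invariant smooth function that vanishes on the stratum.

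\begin{lemma}\label{defining}
Near a point $\xi$ of symplectic or reductive type there is a defining function $\lambda$ which is a reduced Casimir and for which $z(\lambda)$ extends smoothly to a neighborhood of $\xi$.
\end{lemma}

\begin{proof}
In reductive type take $\lambda=c_\fp|_{\ho}$. Since $\ho$ restricts onto $V_\xi^*$, this is a defining function by Proposition \ref{cross}. By \eqref{compare} and \eqref{constant}, $z(\lambda)=R(\tau c_\fp)-\hbar^2|\rho_0|^2$, which is smooth.

In symplectic type we first show that $\Delta-\hbar^2|\rho_0|^2$ is a square. The group $K$ is transitive on the sphere of $V$. Hence the invariant element $\Delta$ is a quadratic polynomial, for the Moyal product, in the number operator.

We evaluate it on the Fock space $\bigoplus_kS^k(V')$, where $V'$ is $V$ with an invariant compatible complex structure. Let $e\in V'$ be a highest weight vector, of weight $\varpi\neq0$, and let $\sigma$ be the sum of the weights of $V'$. For the operators $\hbar^{-1}x_W$, the vector $e^k$ is a highest weight vector of weight $k\varpi+\sigma/2$. So $\Delta$ acts on it by
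\[
\hbar^2\,|k\varpi+\sigma/2+\rho_\fk|^2 .
\]

Transitivity gives $V'=\fk_\C\cdot e$. The weights of $V'$ are therefore $\varpi$ and the $\varpi-\alpha$, each with multiplicity one, where $\alpha$ runs over the positive roots not orthogonal to $\varpi$. The stabilizer $\fk_e$ is the stabilizer algebra of a regular point. It has Cartan subalgebra $\ker\varpi$, and its roots are those orthogonal to $\varpi$. It follows that $\sigma/2+\rho_\fk$ restricts to $\rho_{\fk_e}$ on $\ker\varpi$. The eigenvalue above is thus $\hbar^2|\rho_0|^2+\hbar^2|\varpi|^2(k+k_0)^2$ for a constant $k_0$. Consequently
\[
\Delta-\hbar^2|\rho_0|^2=\ell\star\ell,\qquad \ell=b\,|v|^2+b'\hbar ,
\]
where $v$ is the $V$-component of $w$, and $b\neq0$ and $b'$ are complex constants.

Let $\lambda$ be the restriction of $b|v|^2$ to $\ho$. Setting $\hbar=0$ in \eqref{delta} gives $\lambda^2=c_\fk|_{\ho}$. So $\lambda$ is a reduced Casimir, and it is a defining function by Lemma \ref{chart}(ii). Over the regular points, \eqref{compare} gives $c_\fk=\tilde\lambda^2+c$. Since $\tau\tilde\lambda$ is central, \eqref{delta} and \eqref{constant} now yield
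\[
(\tau\tilde\lambda+\hat\ell)\star(\tau\tilde\lambda-\hat\ell)\star n\equiv0 .
\]
The first factor is invertible there, because its leading term restricts to $2\lambda$. Hence $z(\lambda)=R(n^{-1}\star\hat\ell\star n)$, which is smooth near $\xi$.
\end{proof}

\begin{proposition}\label{firsttwo}
Let $f\in Z(\PP)$ and $j\geq0$. If $\xi$ is of symplectic or reductive type, then $z_j(f)$ stays bounded along some ray of regular points ending at $\xi$.
\end{proposition}

\begin{proof}
Let $F_0$ be the Casimir that Proposition \ref{cross} attaches to $f$. Then $f-F_0$ vanishes on the stratum, so on $\ho$ we have $f=F_0+\lambda f_1$, where $f_1$ is again a reduced Casimir. Repeating this $k$ times and using \eqref{compare}, we get
\[
\tilde f=\sum_{i<k}F_i\tilde\lambda^i+\tilde f_k\tilde\lambda^k ,
\]
where the $F_i$ and $f_k$ are smooth near $\xi$. Since $\tau\tilde\lambda$ is central, $(\tau\tilde\lambda)^{\star i}\equiv z(\lambda)^{\star i}$. By Lemma \ref{defining}, $z(f)$ therefore differs by a smooth series from
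\[
R\bigl(\tau\tilde f_k\star z(\lambda)^{\star k}\bigr).
\]

The coefficient of $\hbar^j$ here involves only derivatives of an order bounded independently of $k$. Choose a ray $\xi+t\zeta$ that lies in $\hreg$ for small $t>0$, and on which the denominators of the corresponding operators $E$ of Proposition \ref{extension} do not vanish identically. Along it, these derivatives of $\tilde f_k$ are $O(t^{-N})$, with $N$ independent of $k$.

On the other hand, in each term of $z(\lambda)^{\star k}$ modulo $\hbar^{j+1}$, all but a bounded number of the $k$ factors are undifferentiated copies of $\lambda$. So these terms vanish at $\xi$ to an order that tends to infinity with $k$. Taking $k$ large proves the claim.
\end{proof}

\subsection{Nilpotent type}
Here Proposition \ref{cross} does not apply. We will instead find a Poisson submanifold that meets $\ho$ in the stratum, and blow it up. The next lemma uses the descent through nilpotent ideals familiar from Mackey theory \cite{Du82}.

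\begin{lemma}\label{descent}
Let $\xi$ be of nilpotent type. For all $\zeta\in\fc^*\oplus\fk^\flat$ near $\xi$ we have $\dim V_\zeta=\dim V$ and $[V_\zeta,V_\zeta]\cap V_\zeta=0$.
\end{lemma}

\begin{proof}
Write $\zeta=\eta+x^\flat$ with $\eta\in\fc^*$ and $x\in\fk$. Starting from $\g_0=\g$, let $\fn_i$ be the ideal of elements of $\g_i$ that act by zero on all composition factors of the $\g_i$-module $\g$, and put
\[
\g_{i+1}=\{a\in\g_i:\Omega_\eta(a,\fn_i)=0\},\qquad\fu_{i+1}=\fn_i\cap\g_{i+1},\qquad\fu_0=0 .
\]
The $\g_i$ are subalgebras containing $\g_\eta\supset\fk$. The space $\fu_i\subset\fn_i$ is an ideal of $\g_i$, and $B(\g_i,\fn_i)=0$. Choose $r$ with $\g_{r+1}=\g_r$.

Every $\sigma\in\eta+\g_r^\flat$, in particular $\zeta$, agrees with $\eta$ on each $\fn_i$. So $\g_{i+1}$ is also the orthogonal of $\fn_i$ in $\g_i$ for $\Omega_\sigma$. If $\fz_i(\sigma)$ denotes the kernel of $\Omega_\sigma$ on $\g_i$, it follows that $\fz_{i+1}(\sigma)=\fz_i(\sigma)+\fu_{i+1}$. Since $\fu_i\subset\fz_i(\sigma)\cap\fn_i\subset\fu_{i+1}$, induction gives
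\begin{equation}\label{kernels}
\fz_i(\sigma)=\g_\sigma+\fu_i .
\end{equation}

We next find a nearby point $\eta'$ with $V_{\eta'}\subset\fn_r$. The algebra $\g_r/\fn_r$ has a faithful semisimple module, so it is reductive. The form $B$ descends to it and is nondegenerate on its derived algebra $\fs$. The cocycle $\Omega_\eta$ descends as well, and for it the center is orthogonal to $\fs$. By Whitehead's lemma it equals $B(e,[\cdot,\cdot])$ on $\fs$ for a unique $e$, which lies in $\fs^\fk$.

The subalgebra $\fs^\fk$ is reductive in $\fs$, so semisimple elements are dense in $e+[\fs^\fk,\fs^\fk]$. Choose a small $y\in[\g_r^\fk,\g_r^\fk]\subset\fc$ whose image $\bar y$ makes $e'=e+\bar y$ semisimple. Put $\eta'=\eta+y^\flat\in\fc^*$. Since $\xi$ is generic, $V_{\eta'}$ is isomorphic to $V$ and is $B$-orthogonal to $\g_{\eta'}$.

By \eqref{kernels}, the image of $\g_{\eta'}$ in $\g_r/\fn_r$ meets $\fs$ exactly in the centralizer $\fs_{e'}$. The image of $V_{\eta'}=[\fk,V_{\eta'}]$ therefore lies in $\fs_{e'}$ and is $B$-orthogonal to it. As $B$ is nondegenerate on $\fs_{e'}$, we get $V_{\eta'}\subset\fn_r$.

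Now $V_{\eta'}$ is the radical of $B$ on the algebra $\fk\oplus V_{\eta'}$, so it is a subalgebra. It is nilpotent and irreducible under $\fk$, and hence abelian.

Let $i$ be minimal with $V_{\eta'}\subset\fn_i$. By irreducibility, $V_{\eta'}\cap\fu_i=0$. Since $\zeta$ and $\eta'$ agree on $\fn_i$, we have $V_{\eta'}\subset\fz_i(\zeta)=\g_\zeta+\fu_i$. Both summands are stable under the projection onto $\fq$, the second because it is a $\fk$-submodule of $\fk^\perp$. Thus
\[
V_{\eta'}\subset V_\zeta+\fu_i .
\]
By semicontinuity $\dim V_\zeta\leq\dim V$. So $V_\zeta$ maps isomorphically onto the image of $V_{\eta'}$ in $\g_i/\fu_i$. This image is abelian. Hence $[V_\zeta,V_\zeta]\subset\fu_i$, while $V_\zeta\cap\fu_i=0$.
\end{proof}

\begin{proposition}\label{third}
Let $f\in Z(\PP)$, and suppose that $z_i(f)$ is a polynomial for all $i<j$. If $\xi$ is of nilpotent type, then $z_j(f)$ is bounded near $\xi$.
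\end{proposition}

\begin{proof}
Consider the map $G\times(\fc^*\oplus\fk^\flat)\to\g^*$, $(g,\zeta)\mapsto g\cdot\zeta$. The annihilator of the image of its differential is $\operatorname{Ad}_gV_\zeta$. By Lemma \ref{descent} the map has constant rank near $(1,\xi)$. Its image is therefore locally a Poisson submanifold $\Sigma$ of codimension $\dim V$. The conormal spaces of a Poisson submanifold are Lie algebras, and by the same lemma those of $\Sigma$ are abelian.

Since $V_\xi\cap\h=0$, the submanifold $\Sigma$ is transverse to $\ho$. The intersection contains the stratum of $\xi$ and has the same dimension, so the two coincide near $\xi$. Choose coordinates $(v,h,y)$ in which $\Sigma=\{v=0\}$, and let $I$ be the ideal of $\Sigma$. Then
\begin{equation}\label{orders}
\{v_i,\cdot\}\in I,\qquad\{v_i,v_k\}\in I^2 .
\end{equation}

Let $Y$ be the real blow-up of a neighborhood of $\xi$ along $\Sigma$. By \eqref{orders} the bivector is a sum of products of vector fields tangent to $\Sigma$, so it lifts to $Y$. This is an instance of Polishchuk's criterion \cite{Po}. The submanifold $L=\{h=0\}\subset Y$ is the blow-up of $\ho$ along the stratum. A line in $V$ has the same stabilizer algebra as a nonzero vector on it. The stabilizer algebras $\h_l$, $l\in L$, thus form a vector bundle over all of $L$. Let
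\[
\A^b=C^\infty(L)[[h,\hbar]],
\]
viewed as a space of sections of $\A$ over the regular points near $\xi$.

We claim that $\tilde f\in\A^b$. Let $l\in L$ lie over $\eta\in\ho$, and let $x\in\h_l$ be small. If $l$ is on the exceptional divisor, then $\eta+x^\flat\in\Sigma$ by the definition of $\Sigma$. So $v(\eta+x^\flat)$ is divisible by a local equation of that divisor, and the quotient is nonzero at $x=0$. Hence $(l,x)\mapsto\eta+x^\flat$ lifts to a smooth map into $Y$.

The differential of the momentum map $h:Y\to\h^*$ sends the Hamiltonian vectors at $l$ onto the annihilator of $\h_l$. It sends the $x$-directions onto a complement. Composing the lifted map with suitable Hamiltonian flows on $Y$, for times $t_1,\dots,t_m$, we therefore get local coordinates $(l,x,t)$ on $Y$ near any point of $L$. The function $(l,x,t)\mapsto f(\eta)$ is smooth. By \eqref{flat} it agrees with $\tilde f$ near each point of $L$ off the exceptional divisor. This proves the claim.

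Now compute $\star'$ and $\tau'$ in the chart $(v,h,y)$, and take $T$ from Lemma \ref{change} with trivial $K$. By \eqref{orders}, each edge of a graph that carries a $v$-derivative contributes one order of vanishing along $\Sigma$ at its source. It removes at most one at its target. So the coefficient of each term vanishes along $\Sigma$ to an order at least the number of $v$-derivatives that fall on the arguments. The space $\A^b$ is stable under $\partial_h$, $\partial_y$ and $v_i\partial_{v_k}$. It is therefore stable under $\star'$ and $\tau'$.

The elements $Th_i=h_i+O(\hbar)$ belong to $\A^b$. The iteration used for \eqref{pbw} now gives
\[
T\tau\tilde f=\tau'\tilde f=u+\sum a_i\star'Th_i,\qquad u\in C^\infty(L)[[\hbar]],\quad a_i\in\A^b .
\]
Thus $z(f)=RT^{-1}u$. On functions of $(v,y)$, the operator $RT^{-1}$ is a series $1+O(\hbar)$ of differential operators with smooth coefficients near $\xi$, and so is its inverse. Comparing coefficients of $\hbar^j$ and using the hypothesis, we see that $z_j(f)-u_j$ is smooth. Finally $u_j$ is bounded near $\xi$, because $L\to\ho$ is proper over a neighborhood of $\xi$.
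\end{proof}

\section{The isomorphism of centers}

We can now put together the construction of Section 4 and the estimates of Section 5.

\begin{theorem}\label{main}
Let $G$ be a Lie group and $H$ a compact subgroup. For every $f\in Z(\PP)$ the functions $z_j(f)$ are polynomials, and only finitely many are nonzero. The map
\[
Z(\PP)\to Z(\D),\qquad f\mapsto\sum_{j\geq0}z_j(f),
\]
is an isomorphism of filtered algebras. It sends a homogeneous element $f$ to an operator with principal symbol $f$.
\end{theorem}

\begin{proof}
The algebra $Z(\PP)$ is graded, so let $f$ be homogeneous of degree $d$. Suppose that some $z_j(f)$ is not a polynomial, and take the least such $j$. By Proposition \ref{generic} and Lemma \ref{poles}, $|z_j(f)|$ tends to infinity at all points of an open subset of a stratum of boundary points. This subset contains a generic point. According to its type, we get a contradiction with Proposition \ref{firsttwo} or Proposition \ref{third}.

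So $z_j(f)$ is an invariant polynomial of degree $d-j$, and it vanishes for $j>d$. We may therefore set $\hbar=1$. By Proposition \ref{generic} we obtain an algebra homomorphism into $Z(\D)$ with the stated principal symbols. In particular it is injective.

The principal symbol of a central operator Poisson commutes with $\operatorname{gr}\D=\PP$, so it belongs to $Z(\PP)$. Subtracting its image lowers the order of the operator. By induction, the map is onto in each filtration degree.
\end{proof}

\begin{corollary}
If $\D$ is commutative, or if the bracket of $\PP$ is zero, then $\D$ and $\PP$ are isomorphic algebras.
\end{corollary}

\begin{proof}
Either hypothesis gives $Z(\PP)=\PP$. By Theorem \ref{main}, $\operatorname{gr}Z(\D)=\operatorname{gr}\D$, so $\D=Z(\D)\simeq\PP$.
\end{proof}

The equivalence of the two hypotheses was first proved by Rybnikov \cite{Ry03}.

\begin{remark}
When $H$ is trivial we have $\tilde f=f$, and Theorem \ref{main} gives the Duflo isomorphism. When $G$ is semisimple and $f$ is the restriction of the quadratic form $B^{-1}$ on $\g^*$, we have $\tilde f=B^{-1}-c$. By \eqref{constant}, the image of $f$ is then the Casimir operator of $\g$ plus $|\rho_\g|^2-|\rho_0|^2$. For a symmetric space this is Harish-Chandra's shift of the Laplacian.
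\end{remark}

\end{document}
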